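\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\TT}{\mathbb T}\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}\newcommand{\cR}{\mathcal R}\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\bB}{\mathbf B}\newcommand{\bM}{\mathbf M}\newcommand{\bS}{\mathbf S}
\newcommand{\bt}{\mathbf t}\newcommand{\nm}{|\cdot|}
\newcommand{\U}{\mathrm U}\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\Eis}{\mathrm{Eis}}\newcommand{\FJ}{\mathrm{FJ}}
\newcommand{\val}{\operatorname{val}}\newcommand{\ord}{\operatorname{ord}}
\newcommand{\diag}{\operatorname{diag}}\newcommand{\Hom}{\operatorname{Hom}}
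\newcommand{\Gal}{\operatorname{Gal}}\newcommand{\tr}{\mathrm{tr}}\newcommand{\ct}{\mathrm{ct}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{conj}{Conjecture}[section]

\begin{document}
\title[Eisenstein series and the Bloch--Kato conjecture]{Eisenstein series for $\U(2,1)$ and the Bloch--Kato conjecture for CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small
\noindent{\bf Résumé :} Soit $\chi$ un caractère de Hecke algébrique de poids $-1$ d'un corps CM. Nous montrons que si sa fonction $L$ s'annule au centre, son groupe de Selmer de Bloch--Kato est non nul, pour tout nombre premier $p$.

\smallskip
\noindent{\bf Abstract:} Let $\chi$ be an algebraic Hecke character of weight $-1$ of a CM field. We show that if its $L$-function vanishes at the centre, then its Bloch--Kato Selmer group is non-zero, for every prime $p$.\par}

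\tableofcontents

\section{Introduction}

\subsection{Statement of the main theorem}
Let $E$ be a CM field, $F$ its maximal totally real subfield, and $\chi$ an algebraic Hecke character of $E$ of weight $-1$, that is, with $|\chi|=\nm^{1/2}$. There are a CM type $\Sigma$ and integers $a_\sigma\geq1$ such that
$$\chi_\infty(z)=\prod_{\sigma\in\Sigma}\sigma(z)^{a_\sigma}\,\bar\sigma(z)^{1-a_\sigma}.$$
The centre of the functional equation of $L(\chi,s)$ is $s=0$. Let $\chi_p$ be a $p$-adic realization of $\chi$. Bloch and Kato predict that $\dim H^1_f(E,\chi_p)$ is the order of vanishing of $L(\chi,s)$ at $0$. In particular:

\begin{conj}\label{conj}
If $L(\chi,0)=0$, then $\dim H^1_f(E,\chi_p)\geq1$.
\end{conj}

Bellaïche and Chenevier \cite{BC1} proved this by an automorphic method under the following hypotheses: $E$ is imaginary quadratic, $\chi\chi^c=\nm$, $a\geq2$, the prime $p$ is split in $E$ and unramified for $\chi$, and the sign of the functional equation is $-1$. We remove all of them.

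\begin{thm}\label{main}
Let $E$ be any CM field, $\chi$ any algebraic Hecke character of $E$ of weight $-1$, and $p$ any prime. If $L(\chi,0)=0$, then
$$\dim H^1_f(E,\chi_p)\geq1 .$$
\end{thm}

Applying this to the Hecke characters of a CM abelian variety, we get:

\begin{cor}
Let $A$ be an abelian variety over a CM field $E$, with complex multiplication defined over $E$. If $\Sel_{p^\infty}(A/E)$ is finite for one prime $p$, then $L(A/E,1)\neq0$.
\end{cor}

When $E$ is imaginary quadratic, the theorem is known for every $p$ by means of elliptic units: see Rubin \cite{Ru} and Burungale--Tian \cite{BT}. Hernandez \cite{He} extended the method of \cite{BC1} to inert primes. For general $E$, the earlier results we know of are of two kinds. The first is Hsieh's divisibility in the main conjecture for CM fields (\cite{Hs}, completed in \cite{BHTY}). To apply it to Conjecture~\ref{conj} one needs, among other things, that $\Sigma$ be a $p$-ordinary CM type. The second consists of parity theorems for Hilbert modular forms (for instance \cite{Ne}, \cite{BKNO}). They apply to conjugate self-dual characters of sign $-1$, under hypotheses at $p$. In Theorem~\ref{main} there is no self-duality and no sign, and $p$ may be inert, ramified or equal to $2$.

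\subsection{The method}

\subsubsection{}
As in \cite{BC1}, we apply Ribet's method to a finite slope family of automorphic forms on a unitary group in three variables. As in \cite{SU} and \cite{Hs}, the congruence comes from an Eisenstein series. To a character $\xi$ we attach a one-parameter family of Eisenstein series on $\U(2,1)$ which deforms $\xi^{-1}\oplus1\oplus\xi^c$. If its constant term is normalized to be $1$, one of its Fourier--Jacobi coefficients is essentially
$$\frac{L(\xi\mu)}{L(\xi)\,L(\xi^+)} .$$
Here $\mu$ is the character of a theta function, and $\xi^+$ is a character of $F$. A pole of the family gives a congruence with cusp forms. Since the ordinary locus may be empty, we build the families with Scholze's substitutes for the Hasse invariant \cite{Sc}.

\subsubsection{}
It was pointed out in \cite[\S9]{BC1} that for $F\neq\Q$ the method may produce an extension between the two outer characters, coming from a unit of $F$. We do not try to exclude such extensions. We show that they split at the places above $p$, and we count them with Iwasawa theory over $F$ (\cite{Wi}; we use \cite{DKSW}, which includes $p=2$). They can account for no more than the zero of $L(\xi^+)$. So Leopoldt's conjecture is not needed. The outcome is an inequality: if the Selmer group of $\xi$ is zero, then the $p$-adic $L$-function vanishes at $\xi\mu$ to at least the same order as at $\xi$.

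\subsubsection{}
It remains to find $\mu$ such that the $p$-adic $L$-function does not vanish at $\chi\mu$. When some $a_\sigma$ equals $1$, this point is not critical, and we cannot evaluate the function there directly. Instead we iterate the inequality along $\chi,\chi\mu,\dots,\chi\mu^J$. For a suitable $J$, the $p$-adic $L$-function is non-zero at the last point because its zeros are isolated. The intermediate Selmer groups are killed by a twist of $p$-power order, which is inserted at the first step and removed at the last.

\subsection{Generalizations}
We prove neither the converse of Theorem~\ref{main} nor a better bound for a multiple zero. The argument measures lengths over a discrete valuation ring, and these do not control the dimension of the Selmer group. It also says nothing about the geometric origin of the extension.

\subsection{Plan of the article}
Part 2 fixes notation and Part 3 constructs the families. Part 4 concerns the $L$-values of $E$ and of $F$. Part 5 computes the Fourier--Jacobi coefficient, and Part 6 proves the inequality. Part 7 produces the twist, and Part 8 concludes.

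\section{Notation and conventions}

\subsection{Fields and characters}
Put $d=[F:\Q]$. Let $\eta$ be the quadratic character of $E/F$, let $c\in G_F$ be a complex conjugation, and put $g^c=cgc$. We write $\A$ for the adeles of $F$ and $\A^p$ for the finite adeles away from $p$. We fix an isomorphism $\C\simeq\overline\Q_p$ and normalize $\val(p)=1$. The letter $k$ denotes a finite extension of $\Q_p$, enlarged when necessary, with ring of integers $\OO$.

Uniformizers correspond to geometric Frobenius elements, so that $\nm$ corresponds to the cyclotomic character $\omega$. We use the same letter for an algebraic Hecke character $\xi$ and for its $p$-adic realization, but $\xi_w$ always means the smooth local component. If $\xi_\infty=\prod_{\sigma:E\to\C}\sigma^{b_\sigma}$, the realization at $w|p$ is $\hat\xi_w=\xi_w\prod_{\sigma|w}\sigma^{b_\sigma}$. We call the $b_\sigma$ the \emph{exponents} of $\xi$. For a de Rham representation, exponents are Hodge--Tate weights normalized in the same way.

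\subsection{Lines of characters}
For $m\in\Z$, let $\cX_m$ be the set of Hecke characters of $E$ of infinity type $\prod_{\sigma\in\Sigma}\sigma^{a_\sigma}\bar\sigma^{1-a_\sigma-m}$. Thus $\chi\in\cX_0$, and $|\xi|=\nm^{(1-m)/2}$ for $\xi\in\cX_m$. For $m\geq0$ put
$$L^*(\xi)=L(\xi^{-1},1)\prod_{\sigma\in\Sigma}\Gamma(m+a_\sigma).$$
By the functional equation, $L^*(\chi)=0$ if and only if $L(\chi,0)=0$. Put $\xi^+=\eta\,\xi|_{\A^\times}$. As a Galois character, $\xi^+$ is the totally odd extension of $\xi\xi^c$ to $G_F$.

A \emph{theta character} is a Hecke character $\mu$ of $E$ with $\mu_\infty=\prod_{\sigma\in\Sigma}\bar\sigma$ and $\mu|_{\A^\times}=\eta\nm_F$. Multiplication by $\mu$ sends $\cX_m$ to $\cX_{m-1}$.

The variable $n$ runs through $M\Z$, where the integer $M$ is replaced by a multiple whenever convenient. We call $n$ \emph{classical} if it is sufficiently large and positive. Put $\xi_n=\xi\mu^{-n}$. Once $M$ is divisible enough, $\mu^n$ is unramified and is the same for any two given theta characters. Moreover $n\mapsto\xi_n$ is then a Galois character with values in $\cA=k\langle n/M\rangle$, and $\xi_n^+=\xi^+\omega^{-n}$. Enlarging $M$ shrinks the disc $\mathrm{Sp}\,\cA$ around $0$. Put $\Lambda_r=k[[n]]/(n^r)$.

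\subsection{Orders}\label{orders}
A sequence $x_n\in\overline\Q_p^\times$ has \emph{order} $e$ if there are $\alpha,\beta$ such that, after enlarging $M$,
$$\val(x_n)=e\val(n)+\alpha n+\beta\quad\text{for all classical }n.$$
The order is unique and additive. For a non-zero meromorphic function of $n$, it is the order of vanishing at $0$. A sequence $bb'^n$ has order $0$. So has $1-bb'^n$, unless $b=1$ and $b'$ is a unit.

\subsection{Selmer groups}\label{selmer}
For $w|p$, let $D(V)$ be the $(\varphi,\Gamma)$-module of a representation $V$ of $G_{E_w}$ over the Robba ring $\cR$. Let $\cR(\delta)$ be the module of rank one attached to a character $\delta$ of $E_w^\times$. Recall from \cite[\S6.2]{KPX} that $t_\sigma\cR(\delta)=\cR(\sigma\delta)$. Recall also that $\Hom(\cR(\delta),\cR(\delta'))$ is a line if $\delta/\delta'=\prod\sigma^{b_\sigma}$ with integers $b_\sigma\geq0$, and is zero otherwise. Put
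$$\mathbf a_w=\prod_{\sigma\in\Sigma,\ \sigma|w}\sigma^{a_\sigma},\qquad\bt_w=\prod_{\sigma\in\Sigma,\ \sigma|w}t_\sigma^{a_\sigma}.$$
For $\xi\in\cX_{-j}$ with $j\geq0$, put
$$\cL_w=\ker\big(H^1(E_w,\xi)\to H^1(\bt_w^{-1}D(\xi))\big).$$
Since $\xi_w\neq1$, we have $\cL_w\simeq H^0(\bt_w^{-1}D(\xi)/D(\xi))$. Each $\sigma\in\Sigma$ above $w$ contributes a line to this space, because exactly one graded piece at $\sigma$ has exponent $0$. Hence $\sum_{w|p}\dim\cL_w=d$.

Let $\Sel(\xi)\subset H^1(E,\xi)$ consist of the classes which are unramified outside $p$ and lie in $\cL_w$ for all $w|p$. If $w\nmid p$ and $\xi_w\neq\nm$, then $H^1(E_w,\xi)=0$ and there is no condition at $w$. A class in $\cL_w$ splits after inverting $t$, so it is crystalline. Therefore
\begin{equation}\label{self}
\Sel(\chi)\subset H^1_f(E,\chi_p).
\end{equation}

\section{$p$-adic families of holomorphic forms}

\subsection{The groups considered}
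Let $G$ be either $\SL_2$ over $F$, or the unitary group $\U(2,1)$ of the $3\times3$ antidiagonal matrix $w_0$ with entries $1$. Let $B=TN$ be the upper triangular Borel subgroup. For $\SL_2$, a form of weight $m$ is a Hilbert modular form of parallel weight $m$.

For $\U(2,1)$, the torus $T$ consists of the $\diag(\alpha,\beta,\bar\alpha^{-1})$ with $\beta\bar\beta=1$, and $N$ consists of the
$$h(x,z)=\begin{pmatrix}1&-\bar x&z\\0&1&x\\0&0&1\end{pmatrix},\qquad z+\bar z+x\bar x=0 .$$
Let $Z$ be the centre of $N$. Through each $\sigma\in\Sigma$, the group acts on $\mathcal D=\{(\tau,u):\tau+\bar\tau+|u|^2<0\}$ by $\gamma\,{}^t(\tau,u,1)=j_\sigma\cdot{}^t(\tau',u',1)$. A \emph{form of weight $m$} and level $K$ is a function $f$ on $\mathcal D^\Sigma\times G(\A_f)/K$, holomorphic in the first variable, with values in $\bigotimes_\sigma\mathrm{Sym}^{a_\sigma-1}(\C\partial_\tau\oplus\C\partial_u)$, such that
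$$f(\gamma y,\gamma g)=\prod_\sigma j_\sigma(\gamma,y)^{m+2a_\sigma-1}\cdot\gamma_*f(y,g)\qquad(\gamma\in G(F)).$$
Its zeroth Fourier--Jacobi coefficient is $f_N(g)\,\partial_\tau^{a-1}$ for a scalar $f_N(g)$, the \emph{constant term} at the cusp $[\infty,g]$. For $m$ large, $f$ is the sum of a cusp form and of the convergent Eisenstein series attached to $f_N$.

In both cases, let $X_K$ be the locally symmetric variety and $X_K^*$ its Baily--Borel compactification. Forms of a given weight are the sections of a coherent sheaf on $X_K^*$. The variety $X_K$ is open and closed in a PEL Shimura variety. So $X_K^*$, these sheaves and all the Hecke correspondences are defined over one field $k$.

\subsection{A substitute for the Hasse invariant}
Write $G_p$, $T_p$, $N_p$ for the points over $F\otimes\Q_p$. Let $T^+\subset T_p$ be the monoid on which the positive roots are integral. Let $t_0=\diag(p,p^{-1})$ or $\diag(p,1,p^{-1})$.

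Embed $G$ in the symplectic group of the $\Q$-vector space $F^2$ or $E^3$. The Hodge line bundle then has automorphy factor $\prod j_\sigma$ or $\prod(j_\sigma^2/\det_\sigma)$. We use two results of Scholze on the minimal compactifications of Siegel varieties.
\begin{itemize}
\item At infinite level there is a map $\pi$ to the Lagrangian Grassmannian, equivariant at $p$ and invariant away from $p$. It identifies $\pi^*\OO(1)$ equivariantly with the Hodge line bundle \cite[Theorem 3.3.18]{Sc}.
\item Given $l$, at deep enough level there is a formal model on which the Hodge line bundle extends to an ample line bundle, and on which the Plücker coordinates define global sections modulo $p^l$ \cite[proof of Theorem 4.3.1]{Sc}.
\end{itemize}
By Serre vanishing, high powers of these sections lift to modular forms.

Restrict $\pi$ to the limit of the Berkovich spaces $X_K^*$ over $\C_p$. The Hodge--Tate filtration is stable under $F$ or $E$ and has fixed signature. So $\pi$ takes values in the flag variety $(\mathbb P^1)^d$ or $(\mathbb P^2)^d$ of $G$, first on $X_K$ and then everywhere by density. Let $o$ be the only point of this variety fixed by $N_p$. A cusp $[\infty,g]$ with $g\in G(\A^p)$ is fixed by $N_p$, so it maps to $o$.

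Choose a basis $s_0,s_1,\dots$ of the restricted linear forms which consists of eigenvectors of $T_p$, with $s_i(o)=0$ for $i>0$. Right translation by $t_0$ multiplies each $s_i/s_0$, $i>0$, by a positive power of $p$. Put $\Omega=\{|s_i|\leq|s_0|\text{ for all }i\}$. It is stable under $T^+$, and the sets $\Omega t_0^l$ shrink to $o$.

\begin{lem}\label{hasse}
Fix a small $K^p$, and let $K_p$ be any sufficiently deep principal congruence subgroup. There are affinoids $\cU'\Subset\cU$ in $X^*_K$, a scalar form $H$ with automorphy factor $\prod j_\sigma^M$ and $H_N(1)=1$, and a character $\varrho$ of $T_p$, such that:
\begin{itemize}
\item[i)] the preimage of $\cU$ is $\pi^{-1}(\Omega)$, and $\pi^{-1}(\Omega t_0)$ maps into $\cU'$;
\item[ii)] $H$ is invertible on $\cU$, and for $g\in G(\A^p)\times T^+$ we have $|gH/(\varrho(g_p)H)-1|\leq|p|^2$ on $\pi^{-1}(\Omega)$.
\end{itemize}
\end{lem}

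{\it Proof:} By the above there are an integer $l$ and sections $H_i$ of the $l$-th power of the Hodge bundle with $|H_i-s_i^l|\leq|p|^2\max_{i'}|s_{i'}|^l$. We may take them over $k$. They have no common zero, so they define a finite map to a projective space. Put $\cU=\{|H_i|\leq|H_0|\}$ and $\cU'=\{|H_i|\leq|pH_0|\text{ for }i>0\}$. Then i) holds. Since $s_0$ is invariant under $G(\A^p)$ and is an eigenvector of $T_p$, ii) holds for $H_0$.

For $\U(2,1)$, multiply $H_0$ by $\vartheta\circ\det$, where $\vartheta$ is an automorphic character of $\U(1)$ which removes $\det$ from the automorphy factor. The values of $\vartheta$ away from $p$ lie in a compact subgroup of $k^\times$. So ii) holds for a power of this product. $\square$

\subsection{Families}\label{families}
We follow Coleman \cite{Co}. Fix $m_0\in\Z$ and let $\cF$ be the sheaf of forms of weight $m_0$. Put $\bB=H^0(\cU,\cF)\hat\otimes\cA$. For $g\in G(\A^p)\times T^+$, let $KgK=\coprod\gamma K$ act on $\bB$ by
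$$f\mapsto\sum_\gamma(\gamma f)\cdot\big(\gamma H/\varrho(g_p)H\big)^{n/M}.$$
When $M$ is enlarged, $H$ and $\varrho$ are replaced by powers. Write $U_t$ for the operator attached to $t\in T^+$. By Lemma~\ref{hasse} i), $U_{t_0}$ is compact. So, after shrinking the disc, the part of $\bB$ of slope at most a given bound is a direct summand, finite and free over $\cA$.

Division by $H^{n/M}$ maps forms of weight $m_0+n$ to the fibre of $\bB$ at $n$. It commutes with the Hecke operators, up to the factor $\varrho(t)^{-n/M}$ for $U_t$. It is injective, since by weak approximation every component of $X_K^*$ contains a cusp $[\infty,g]$ with $g\in G(\A^p)$.

\begin{lem}\label{jets}
Let $y\in\cU(\overline\Q_p)$ be a point or a cusp, and let $\lambda$ be a linear form on $\cF_y/\mathfrak m_y^l\cF_y$. View forms near $y$ as holomorphic functions on the symmetric domain. For $f\in\bB$, the function $n\mapsto H(y)^{-n/M}\lambda(f(n)H^{n/M})$ is analytic.
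\end{lem}

{\it Proof:} The algebraic, complex and rigid local rings at $y$ have the same completion. Modulo $\mathfrak m_y^l$, the function $(H/H(y))^{n/M}$ is a polynomial in $n$. $\square$

\section{Values of $L$-functions}

\subsection{The $L$-values of $E$}
The next proposition gives the germ of a $p$-adic $L$-function in one variable. The method is that of Katz \cite{Ka}, with the CM point moved close to the ordinary locus. See \cite{KS} for non-ordinary $p$-adic $L$-functions at unramified primes.

\begin{prop}\label{Lp}
There are $L_p\in\cA$ and non-zero $b,b'$ such that, for all $n\geq0$ in $M\Z$,
$$L_p(n)=bb'^n\,L^*(\chi_n)\prod_{w|p}L_w(\chi_n,0)^{-1}.$$
\end{prop}

{\it Proof:} Take $G=\SL_2$, $m_0=1$, and $K_p$ of level $p^r$ with $r$ large. Let $\phi=\phi^p\otimes\phi_p$ be a $K$-invariant Schwartz function on $\A_f^2$. Assume that the symplectic Fourier transform $\hat\phi_p$ is the indicator function of $(1,0)+p^r\OO_{F,p}^2$. Put
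$$G_n(\phi)(\tau,g)=\frac{\Gamma(n+1)^d}{(-2\pi i)^{(n+1)d}}\sum_{(x,y)}\phi((x,y)g)\,\mathrm N(x\tau+y)^{-n-1}.$$
The sum is over $F^2\smallsetminus0$ modulo a fixed small group of totally positive units of finite index. For $n=0$ it is defined by Hecke summation.

The $q$-expansion is given by the Fourier transform of $\phi$ in the second variable (\cite[\S6]{DR}, \cite[\S3]{Ka}). This transform is supported on pairs $(x,y')$ with $y'$ a unit at $p$. So a non-constant coefficient is a fixed finite combination of the $\mathrm N(y')^n$. The constant term is a fixed combination of values at $-n$ of partial zeta functions without Euler factors at $p$. By \cite{DR}, these are all analytic near $n=0$. The same formulas hold at $n=0$, because the additional constant term in weight one involves only $y'=0$.

We have $U_{t_0}\hat\phi_p=\hat\phi_p(p\,\cdot)$. Hence $U_{t_0}G_n(\phi)=p^{(1-n)d}G_n(\phi^p(p\,\cdot)\otimes\phi_p)$. Applying $t_0\in G(F)$ to the constant term of $H$ shows that $\val\varrho(t_0)=-Md$. Dilation by $p$ has finite order on $\phi^p$. So $G_n(\phi)/H^{n/M}$ has slope $d$ for all $n\geq 0$.

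We claim that the $q$-expansion at $\infty$ is injective on the finite slope part of the fibre of $\bB$ at $0$. The image of $\pi^{-1}(o)$ in $X_K^*$ is an Igusa covering of the ordinary locus \cite[\S3.3]{Sc}. It is connected by Ribet's irreducibility theorem \cite[\S4]{DR}. So a section $f$ with zero $q$-expansion vanishes on a connected component of $\cU$ which contains this image. By compactness it vanishes on $\pi^{-1}(\Omega t_0^l)$ for some $l$. Then $U_{t_0}^lf=0$, which proves the claim.

After shrinking the disc, finitely many Fourier coefficients therefore form a system of coordinates on the part of $\bB$ of slope $\leq d$ (Lemma~\ref{jets}). It follows that the $G_n(\phi)/H^{n/M}$, for $n\geq0$, are the specializations of one element of $\bB$.

Choose $\tau_0\in E$ with $\mathrm{Im}\,\sigma(\tau_0)>0$ for $\sigma\in\Sigma$. Identify $(x,y)\in F^2$ with $x\bar\tau_0+y\in E$. Choose $g\in G_p$ such that $\pi([\tau_0,g])$ is in the big cell around $o$ and $(1,0)g^{-1}$ is invertible in $E\otimes\Q_p$. Both conditions are Zariski open and non-empty. Put $g_p=gt_0^l$ with $l$ large. Then $[\tau_0,g_p]\in\cU$, and $\prod_{w|p}\chi_{n,w}$ is constant on the support of $g_p\hat\phi_p$.

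The Maass--Shimura operator of order $(a_\sigma-1)_\sigma$ sends $\Gamma(n+1)^d\,\mathrm N(x\tau+y)^{-n-1}$ to a function whose value at $\tau_0$ is a constant times
$$\prod_\sigma\Gamma(n+a_\sigma)\,\sigma(\alpha)^{a_\sigma-1}\bar\sigma(\alpha)^{-a_\sigma-n},\qquad\alpha=x\bar\tau_0+y.$$
Apply it to $G_n(\phi(\beta\,\cdot))$, evaluate at $[\tau_0,g_p]$, and sum against $\chi_n^{-1}(\beta)|\beta|$ over representatives $\beta$, prime to $p$, of a ray class group of $E$. Up to a factor $bb'^n$, the result is $\prod\Gamma(n+a_\sigma)$ times Tate's integral of $g_p\phi$ against $\chi_n^{-1}\nm$ over the finite ideles. For $n=0$ this holds by analytic continuation.

Choose $\phi^p$ so that the local integrals away from $p$ are the Euler factors. By Tate's local functional equation and the choice of $g_p$, the integral at $p$ is $\prod_{w|p}L_w(\chi_n^{-1},1)/L_w(\chi_n,0)$ up to a factor $bb'^n$. Finally, the Maass--Shimura operator is a differential operator whose coefficients are polynomials in $n$. Lemma~\ref{jets} concludes. $\square$

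\subsection{The $L$-values of $F$}
Let $S$ be a finite set of finite places of $F$. Assume that it contains the places above $p$ and places of two other residue characteristics. Let $\xi\in\cX_{-j}$ with $j\geq0$, with $\xi^+$ unramified outside $S$. Put $m=n-j$ and
$$Z(n)=\Gamma(m)^d\,L^S((\xi_n^+)^{-1},1).$$

\begin{prop}\label{iwasawa}
The sequence $Z(n)$ has an order $e\geq0$. For every $r$, the classes in $H^1(G_{F,S},\xi_n^+\otimes\Lambda_r)$ which are trivial at all $v|p$ form a module of length at most $e$.
\end{prop}

{\it Proof:} Let $P$ be the set of places above $p\infty$, and let $P'=S\smallsetminus P$. For $i\geq2$, let $F_i$ be the CM field generated over $F$ by $\mu_{p^i}$ and the field cut out by $\xi^+\omega^{-1-j}$. Let $\Delta_i=\Gal(F_i/F)$. The $P$-depleted and $P'$-smoothed Stickelberger elements $\Theta_i$ define a measure. By \cite{DR}, its value at $\xi_n^+$ is an analytic function $Z_p(n)$, with
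$$Z_p(n)=L^P(\xi_n^+,0)\prod_{v\in P'}L_v(\xi_n^+,-1)^{-1}$$
for classical $n$. By the functional equation, $Z(n)/Z_p(n)$ has order $0$. This gives the first assertion.

We use \cite[Theorem 1.2]{DKSW}, which holds for every $p$. Let $C_i$ be the ray class group of $F_i$ of modulus $P'$, divided by the classes of the places above $p$. Let $Y_i$ be the group of divisors of degree zero on the places above $P$. There is an exact sequence
$$0\to C_i\to\nabla_i\to Y_i\to0,$$
and the theorem says that the Fitting ideal of $\nabla_i\otimes_{\Z[\Delta_i]}\Z_p[\Delta_i]/(1+c)$ is generated by $\Theta_i$.

Fix a classical $n$. Tensor the sequence with $V=(\OO/p^l)((\xi_n^+)^{-1})$, where $i\gg l\gg0$, and take homology. The groups $H_1(\Delta_i,Y_i\otimes V)$ have order bounded independently of $i,l,n$. Indeed, $\xi^+$ is non-trivial on the decomposition group of each place of $P$, and the $\Delta_i$ are abelian with boundedly many generators. So if $C=\varprojlim C_i\otimes\OO$, the Fitting ideal of $C\otimes_{\xi_n^+}\OO$ has valuation at most $e\val(n)+O(1)$. Letting $n$ tend to $0$, we see that the localization of the Iwasawa module $C$ at $\xi^+$ has length at most $e$.

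Since $\xi^+\neq1$, restriction to $\bigcup F_i$ embeds the module of the statement into the module of equivariant maps $C\to\xi_n^+\otimes\Lambda_r$. $\square$

\section{Theta functions and Eisenstein series}

From now on $G=\U(2,1)$.

\subsection{Review of the Weil representation}\label{weil}
Fix a character of $Z(\A)/Z(F)$ whose component at $\sigma$ is $z\mapsto e^{-2\pi r_\sigma z}$ with $r_\sigma>0$. Let $W=\otimes W_v$ be the corresponding Heisenberg representation of $N(\A)$, and $\theta$ its theta functional. Let $\alpha\in\A_E^\times$ act on $N(\A)$ through $\langle\alpha\rangle=\diag(1,\alpha/\bar\alpha,1)$. Then $W$ extends to a unitary representation of $N(\A)\rtimes\A_E^\times$. It is the Weil representation of $\U(1)$ divided by its splitting character, and it has the following properties (\cite[\S3]{GR}, \cite{MS1}, \cite{MS2}).
\begin{itemize}
\item[a)] $\theta$ is invariant under $N(F)\rtimes E^\times$, and $\A^\times$ acts by $\eta$.
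\item[b)] The vacuum vector $\Phi^0_\sigma$ has matrix coefficient $h(x,z)\mapsto e^{2\pi r_\sigma\bar z}$, and $\alpha\in\C^\times$ acts on it by $\bar\alpha/\sqrt{\alpha\bar\alpha}$.
\item[c)] If $v=w\bar w$ splits, identify $G(F_v)$ with $\GL_3(E_w)$. Then $W_v=\mathcal S(F_v)$. The root group $(2,3)$ acts by translations and the root group $(1,2)$ by multiplication by characters. An element $\alpha\in E_w^\times$ sends $\Phi(y)$ to $|\alpha|^{-1/2}\Phi(y/\alpha)$.
\item[d)] For almost all $v$, the central character has conductor $\OO_v$, and there is a unit vector $\Phi_v^0$ fixed by $N(\OO_v)\rtimes\OO_{E_v}^\times$.
\item[e)] For each character of $E_v^\times$, the equivariant linear forms on $W_v$ form a space of dimension at most one.
\end{itemize}

Fix a finite set $S_0$ of finite places of $F$. We require it to contain the places above $2p$, places of two other residue characteristics, the places where $E/F$ or $\chi$ ramifies, and the exceptions to d). We also require the places above $S_0$ to generate the class group of $E$.

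For a theta character $\mu$, put $\mu_u=\mu\nm^{-1/2}$ and
$$\theta_\mu(\Phi)=\int_{E^\times\A^\times\backslash\A_E^\times}\theta(W(\alpha)\Phi)\,\mu_u(\alpha)^{-1}d\alpha .$$
We call $\mu$ \emph{admissible} if $\theta_\mu$ is non-zero on $\Phi^0_\infty\otimes W_f$.

\begin{lem}\label{exist}
Suppose given, for each $v\in S_0$, a finite set of characters of $\OO_{E_v}^\times$. There is an admissible $\mu$ whose restriction to $\OO_{E_v}^\times$ is outside this set for each $v\in S_0$.
\end{lem}

{\it Proof:} By c) and e), infinitely many characters of $\OO_{E_v}^\times$ occur in $W_v$. Choose $\Phi=\Phi_\infty^0\otimes\bigotimes\Phi_v\neq0$ such that, for $v\in S_0$, $\Phi_v$ is an eigenvector for a permitted character. The function $h\mapsto\theta(W(h)\Phi)$ is non-zero. By weak approximation for $N$, we can therefore change $\Phi$ at finite places outside $S_0$ so that $\theta(\Phi)\neq0$. Take for $\mu_u$ a character which occurs in the function $\alpha\mapsto\theta(W(\alpha)\Phi)$. By a) and b), $\mu$ is a theta character. $\square$

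\begin{lem}\label{bounded}
For $\Phi\in\Phi^0_\infty\otimes W_f$, the numbers $\theta(W(h)\Phi)$, $h\in N(\A_f)$, are $p$-adically bounded.
\end{lem}

{\it Proof:} By strong approximation, they are values of $\vartheta(h)=\theta(W(h)\Phi)$ at points of $N(F)\subset N(F_\infty)$. The function $\vartheta$ is invariant under a lattice, which we may take stable under $[2]:h(x,z)\mapsto h(2x,4z)$. Divide $N(F_\infty)$ by this lattice and by the kernel of the central character. We obtain the circle bundle in a $\mathbb G_m$-torsor over an abelian variety. The theta function $\vartheta$ extends to an algebraic function of degree one on the torsor, and $[2]$ extends to an algebraic map of degree four on the fibres.

View these objects over $\overline\Q_p$, and choose a model metric on the torsor. Then $\log\|[2]y\|-4\log\|y\|$ is bounded. So $\log\|y\|$ is bounded on the points with finite orbit under $[2]$, and these include the points of $N(F)$. Since $|\vartheta(y)|/\|y\|$ is bounded, the lemma follows. $\square$

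\subsection{The Eisenstein series}\label{eis}
Until the end of Part 6 we fix $\xi\in\cX_{-j}$ with $j\geq0$, an admissible $\mu$, and a finite set $S\supset S_0$ outside which $\xi$ and $\mu$ are unramified. We assume:
\begin{equation}\label{R}\tag{R}
\xi_w\neq\nm\quad\text{and}\quad(\xi\mu)_w\neq\nm\qquad\text{for every $w$ above $S$}.
\end{equation}
Put $m=n-j$. By e), $\theta_\mu$ is a product of local forms $\ell_v$. Choose $\Phi=\Phi^0_\infty\otimes\bigotimes\Phi_v$ with $\theta_\mu(\Phi)\neq0$. We may take $\Phi_v=\Phi_v^0$ for $v\notin S$, as the formulas for $\ell_v$ in \S\ref{unram} show. Let $K_v=G(\OO_v)$ for $v\notin S$. For $v\in S$, let $K_v$ be a principal congruence subgroup so deep that $\xi$ is trivial on $T\cap K_v$, that $N\cap K_v$ fixes $\Phi_v$, and that Lemma~\ref{hasse} applies.

Consider the normalized induction of $\diag(\alpha,\beta,\bar\alpha^{-1})\mapsto\xi_n^{-1}(\alpha)$. For $v\in S$, let $b_v$ be the section supported on $Bw_0K_v$ and equal to $1$ on $w_0K_v$. Let $b'_v$ be the analogous section for the $w_0$-conjugate character, and $\mathcal I$ the standard intertwining operator from that induction to ours. Define $\varphi_n=\otimes\varphi_{n,v}$ as follows:
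\begin{itemize}
\item for $v\notin S$, $\varphi_{n,v}$ is the spherical vector;
\item for $v\in S$ not above $p$, $\varphi_{n,v}=b_v$;
\item for $v|p$, $\varphi_{n,v}=\mathcal I(b'_v)/\mathrm{vol}(N\cap K_v)$.
\end{itemize}
We shall see in \S\ref{atp} that $\mathcal I$ is defined and invertible for classical $n$. For $v|p$ we have $\varphi_{n,v}(1)=1$. Moreover $b'_v$, and hence $\varphi_{n,v}$, is an eigenvector of the $U_t$. For classical $n$, the series
$$\Eis_n(y,g)=\sum_{\gamma\in B(F)\backslash G(F)}\varphi_n(\gamma g)\,\prod_\sigma j_\sigma(\gamma,y)^{1-m-2a_\sigma}\,\gamma^*\partial_\tau^{a-1}$$
converges to a form of weight $m$ and level $K$, with constant term $\varphi_n$.

\subsection{A Fourier--Jacobi coefficient}
Let $\mathrm{div}$ be the operator which sends $\sum f_I\partial^I$ to the function $\sum\partial^I(f_I)$. It commutes with $N(F_\infty)$, which acts by affine maps. Let $y_0$ be the point with coordinates $(-1,0)$ at each $\sigma$. Put
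$$\FJ(f)=\sum_\alpha\mu_u(\alpha)^{-1}\int_{N(F)\backslash N(\A)}(\mathrm{div}f)(h_\infty y_0,h_f\langle\alpha\rangle)\,\theta(W(h)W(\alpha)\Phi)\,dh .$$
Here $\alpha$ runs through finite ideles, trivial at $p$, which represent a sufficiently large ray class group of $E$.

This linear form involves one Fourier--Jacobi coefficient at each of finitely many cusps of $\cU$. A function which vanishes at a cusp has only totally positive indices there. So $\FJ$ vanishes on sections which vanish to high order at these cusps. By Lemmas~\ref{hasse} ii) and~\ref{jets},
\begin{equation}\label{fjan}
n\mapsto\FJ(f(n)H^{n/M})\quad\text{is analytic for every }f\in\bB.
\end{equation}
The Euler product which follows is of the kind computed in \cite{GR} and \cite{MS2}. We give the calculation because the exact local factors matter.

\begin{prop}\label{fj}
The sequence $\FJ(\Eis_n)\cdot Z(n)\,L^*(\xi_n)/L^*(\xi_n\mu)$ has order $0$.
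\end{prop}

The rest of this part is the proof. Only the open Bruhat cell contributes to $\FJ(\Eis_n)$. Unfold the integral and conjugate $h_f$ by $\langle\alpha\rangle$. This element commutes with $w_0$ and acts trivially on the left on $\varphi_n$. We obtain a constant times an archimedean integral times the product of the
$$\mathcal J_v=\ell_v(\Phi_v)^{-1}\int_{N(F_v)}\varphi_{n,v}(w_0h)\,\ell_v(W(h)\Phi_v)\,dh .$$
For $v\in S$ not above $p$, $\mathcal J_v$ is a non-zero constant.

\subsubsection{The archimedean places}
We have $w_0(\tau,u)=(1/\tau,u/\tau)$ and $j=\tau$. So the term of $w_0$ at $\sigma$ is $\pm\tau^{-m-a}(\tau\partial_\tau+u\partial_u)^{a-1}$, a symmetric power of the Euler vector field. By Euler's identity, its image under $\mathrm{div}$ is
$$\pm\,m(m+1)\cdots(m+a-2)\,\tau^{-m-a}.$$
Integration over $Z(\mathbb R)$ turns $\tau^{-m-a}$ into a constant times $(-2\pi r_\sigma)^{m}e^{2\pi r_\sigma\tau}/\Gamma(m+a)$. By b) and Schur orthogonality, the remaining integral multiplies $\Phi^0_\sigma$ by a non-zero constant. Up to a factor $bb'^n$, the archimedean contribution is therefore
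\begin{equation}\label{arch}
\prod_\sigma\frac{\Gamma(m+a_\sigma-1)}{\Gamma(m)\,\Gamma(m+a_\sigma)} .
\end{equation}

\subsubsection{The places outside $S$}\label{unram}
We claim that
\begin{equation}\label{euler}
\mathcal J_v=\frac{L_v((\xi_n\mu)^{-1},1)}{L_v(\xi_n^{-1},1)\,L_v((\xi_n^+)^{-1},1)} .
\end{equation}
Let $q$ be the norm of $v$ and $\varpi$ a uniformizer. If $v$ is inert, then $\ell_v=\langle\cdot,\Phi_v^0\rangle$, and the integrand is supported on $Z(F_v)N(\OO_v)$. The integral is $1-\xi_n^{-1}(\varpi)q^{-2}$. The two other factors of \eqref{euler} cancel, since $\mu(\varpi)=-1/q$.

If $v=w\bar w$, then $\ell_v=\sum_{i\in\Z}\mu_u(\varpi_w)^i\langle\cdot,W(\varpi_w^i)\Phi_v^0\rangle$. Put
$$A=\xi_{n,\bar w}^{-1}(\varpi)/q,\quad A'=\xi_{n,w}^{-1}(\varpi)/q,\quad X=\mu_w(\varpi),\quad X'=\mu_{\bar w}(\varpi),$$
and $P=qAX$, $P'=qA'X'$. Then $XX'=1/q$ and $\ell_v(\Phi_v^0)=(1-1/q)/((1-X)(1-X'))$. If $h$ has entries $h_{12},h_{23},h_{13}$, then $\varphi_{n,v}(w_0h)=A^sA'^{s'}$, where
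$$q^s=\max(1,|h_{12}|,|h_{13}|),\qquad q^{s'}=\max(1,|h_{23}|,|h_{13}-h_{12}h_{23}|).$$
For $i\geq0$, the $i$-th matrix coefficient is supported on $|h_{12}|\leq q^i$, $|h_{23}|\leq1$. By right invariance we may take $h_{23}=0$, and it is then $q^{-i/2}$ times the central character at $h_{13}$. Integrating first over $h_{13}$, we find that the $i$-th term is
$$X^i\Big(1-AA'+(1-A')(1-1/q)\sum_{s=1}^i(qA)^s\Big).$$
The terms with $i<0$ are symmetric. Summing gives
\begin{align*}
\mathcal J_v&=1-AA'+(1-A')\frac{P-A}{1-P}+(1-A)\frac{P'-A'}{1-P'}\\
&=\frac{(1-A)(1-A')(1-qAA')}{(1-P)(1-P')} .
\end{align*}
Since $P=(\xi_n\mu)^{-1}_{\bar w}(\varpi)/q$, this is \eqref{euler}.

\subsubsection{The places above $p$}\label{atp}
We show that $\mathcal J_v$ has order $0$. Let $\xi'$ be the universal unramified twist of $\xi_v$, with values in a ring of Laurent polynomials. Let $Q$ be the module of coinvariants of $\mathrm{Ind}(\xi'^{-1})\otimes W_v\otimes\mu_u^{-1}$ under $N(F_v)\rtimes E_v^\times$. The integral which defines $\mathcal J_v$ is a linear form on a specialization of $Q$.

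Filter the induction by Bruhat cells. By e), the open cell contributes the submodule generated by $b_v\otimes\Phi_v$. A cell on which $Z$ acts trivially contributes nothing. No other cell remains unless $v=w\bar w$, in which case two remain. For one of them the stabilizer in $N$ is the root group $(1,2)$, whose coinvariants in $W_v$ are given by $\Phi\mapsto\Phi(0)$. By c), $E_w^\times$ acts on the contribution of this cell by $\xi'_{\bar w}\mu_w^{-1}=(\xi'\mu)_{\bar w}\nm^{-1}$. The other cell is symmetric.

So, away from the divisors $(\xi'\mu)_w=\nm$ for $w|v$, the module $Q$ is generated by $b_v\otimes\Phi_v$. It is free on this element, on which the integral is non-zero throughout its domain of convergence. The same holds for the conjugate character and $b'_v$, away from the divisors $(\xi'\mu)_w=1$.

The operator $\mathcal I$ is rational, and it is defined and invertible outside finitely many divisors. When $v$ splits, these are given by $\xi'_w$, $\xi'_{\bar w}$ or $\xi'_w\xi'_{\bar w}$ belonging to $\{1,\nm^{\pm1}\}$. Hence $\mathcal I(b'_v)\otimes\Phi_v=C\cdot b_v\otimes\Phi_v$, where $C$ is a monomial times a product of powers of the equations of all these divisors.

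At $\xi'=\xi_{n,v}$ each equation takes the form $1-bb'^n$. If $v$ is not split, or if the equation involves $\xi'_w\xi'_{\bar w}$, then $b'$ is not a unit, because $\mu\mu^c=\nm$. In the other cases $b\neq1$, by \eqref{R} and because $|\xi|$ and $|\xi\mu|$ are positive powers of $\nm$. So $\mathcal J_v$ has order $0$.

For the same reasons, the Euler factors of $L(\xi_n^{-1},1)$ and of $L((\xi_n\mu)^{-1},1)$ at $S$ have order $0$. With \eqref{arch} and \eqref{euler}, this proves Proposition~\ref{fj}. $\square$

\section{$p$-adic deformation of $\xi^{-1}\oplus1\oplus\xi^c$}

The goal of this part is the following inequality.

\begin{prop}\label{key}
Under the hypotheses of \S\ref{eis}, assume that $\Sel(\xi)=0$. Then the sequence $L^*(\xi_n\mu)/L^*(\xi_n)$ has an order, which is $\geq0$.
\end{prop}

\subsection{Classical forms}\label{classical}
Let $\cH$ be the commutative algebra generated by the $U_t$, $t\in T^+$, and by the spherical Hecke algebras at the split places outside $S$. Let $f$ be an eigenform of classical weight $m$ on which the $U_t$ are invertible. By Casselman's canonical lifting, their eigenvalues define a character which occurs in the normalized Jacquet module at $p$. Write it as $\kappa\cdot\xi_n^{-1}(\alpha)$, so that $\kappa=1$ for $\Eis_n$. Its base change at $w|p$ is a triple $(\lambda_{1,w},\lambda_{2,w},\lambda_{3,w})$, with
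$$\lambda_{1,w}=\kappa_w\,\xi_{n,w}^{-1},\qquad\kappa_w(\alpha)=\kappa(\diag(\alpha,1,\bar\alpha^{-1})),$$
$\lambda_{2,w}(\alpha)=\kappa(\langle\alpha\rangle)$ and $\lambda_{3,w}(\alpha)=\lambda_{1,\bar w}(\bar\alpha)^{-1}$.

There is a semisimple representation $\rho:G_{E,S}\to\GL_3(\overline\Q_p)$ attached to the Hecke eigenvalues of $f$, with the following properties.
\begin{itemize}
\item $\rho\simeq\rho^\perp$, where $\rho^\perp(g)={}^t\rho(g^c)^{-1}$.
\item At $w|p$, $\rho$ is de Rham with the same exponents as $\xi_n^{-1}\oplus1\oplus\xi_n^c$. Its Weil--Deligne representation has semisimplification $\lambda_{1,w}\oplus\lambda_{2,w}\oplus\lambda_{3,w}$.
\item For an irreducible constituent $\rho'$ with $\rho'\simeq\rho'^\perp$, the matrix of this isomorphism is symmetric.
\end{itemize}
For Eisenstein series $\rho$ is a sum of three characters and this is clear. For cusp forms it follows from Rogawski's base change \cite[Chapters 12--14]{Ro}, from \cite{CH} and \cite{BLGGT}, and from the sign theorem of \cite{BC3}.

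Suppose that $\kappa$ is unramified and $p$-adically close to $1$, and that $n$ is classical. Then
\begin{equation}\label{regular}
\lambda_{i,w}/\lambda_{i',w}\notin\{1,\nm^{\pm1}\}\quad\text{for }i\neq i'.
\end{equation}
Indeed, at a uniformizer, such a ratio is close to a sequence $bb'^n$. If $b'$ is not a unit, its valuation is unbounded. If $b'$ is a unit, the ratio is close to $\xi_w^{\pm1}$ or $(\xi^c)_w^{\pm1}$, and \eqref{R} applies. In particular the characters in the Jacquet module of the corresponding principal series are distinct.

\begin{lem}\label{unique}
For classical $n$, a form of weight $m$ with the eigenvalues of $\Eis_n$, whose constant term vanishes on $G(\A^p)$, is zero.
\end{lem}

{\it Proof:} The eigenvalues at a split place are too large for a unitary representation, so the cuspidal component is zero. The form is then an Eisenstein series induced from $\xi_n^{-1}$. By \eqref{regular}, its section is $\varphi^p\otimes\bigotimes_{v|p}\varphi_{n,v}$ for some $\varphi^p$. The restriction of this section to $G(\A^p)$ is $\varphi^p$. $\square$

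\subsection{The congruence}\label{congruence}
Take $m_0=-j$ in \S\ref{families}, and fix a classical $n_1$. Let $\bM\subset\bB$ be the set of $f$ such that, for every $n\geq n_1$, $f(n)H^{n/M}$ is a form of weight $m$ whose constant term on $G(\A^p)$ is a multiple $\ct(f)(n)\,\varphi_n$. This is a closed submodule. By weak approximation for $T$, the constant term on $G(\A^p)$ determines the constant term on $G(\A^p)\times T_p$. So $\bM$ is stable under $\cH$.

For $g\in G(\A^p)$, both $\varphi_n(g)$ and $H_N(g)^{n/M}$ are analytic in $n$. Thus $\ct:\bM\to\cA$ is a continuous linear form, on which $\cH$ acts by the eigenvalues of $\Eis_n$.

The form $\ct$ is surjective. Indeed, let $g_i\in G(\A^p)$ represent the distinct cusps $[\infty,g]$ with $g\in G(\A^p)$. Let $f_i$ be the Eisenstein series of weight $n_1-j$ with constant term $1$ at $g_i$ and $0$ at the other cusps. It exists because $K_p$ is deep: the stabilizer of a cusp maps in $T$ to units of $F$ of norm $1$. Then
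$$\sum_i\varphi_n(g_i)\,H_N(g_i)^{(n_1-n)/M}\,f_i\,H^{-n_1/M}$$
belongs to $\bM$ and has $\ct=1$.

Shrink the disc and apply the Riesz projector which cuts out, in the fibre of $\bB$ at $0$, the generalized eigenspace of the Eisenstein eigenvalues. It is a limit of elements of $\cH\otimes\cA$. We obtain a finite free $\cA$-module $\bM^\flat\subset\bM$ and an exact sequence
$$0\to\bS\to\bM^\flat\xrightarrow{\ \ct\ }\cA\to0 .$$
By Lemma~\ref{unique}, the Eisenstein eigenvalues do not occur in $\bS\otimes\mathrm{Frac}\,\cA$. So there is a unique eigenvector $\mathcal E\in\bM^\flat\otimes\mathrm{Frac}\,\cA$ with $\ct(\mathcal E)=1$. By the same lemma, $\mathcal E(n)H^{n/M}=\Eis_n$ for classical $n$.

Let $r\geq0$ be the order of the pole of $\mathcal E$ at $0$. By \eqref{fjan}, $\FJ(\Eis_n)$ is meromorphic of order $\geq-r$. Let $e$ be the order of $Z(n)$. By Proposition~\ref{fj}, in order to prove Proposition~\ref{key} it is enough to show that
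\begin{equation}\label{goal}
r\leq e .
\end{equation}
We may assume $r>0$. Let $\OO(\cY)$ be the image of $\cH\otimes\cA$ in $\mathrm{End}(\bS)$. The curve $\cY$ is finite and flat over the disc, with a single point $x_0$ above $0$. Choose $f\in\bM^\flat$ with $\ct(f)=1$. Near $0$, the element $n^r(\mathcal E-f)$ lies in $\bS$, is non-zero modulo $n$, and is an eigenvector modulo $n^r$. So the Eisenstein eigenvalues define a surjection
\begin{equation}\label{cong}
\OO(\cY)\to\Lambda_r .
\end{equation}

\subsection{Galois pseudocharacters}
Dividing the $U_t$ by their Eisenstein eigenvalues, we get a character $\kappa:T_p\to\OO(\cY)^\times$ which interpolates the $\kappa$ of \S\ref{classical}. It is smooth and trivial at $x_0$, hence unramified. For $w|p$ put
$$\delta_w=\kappa_w\,\hat\xi_{n,w}^{-1}\,\mathbf a_w:E_w^\times\to\OO(\cY)^\times .$$
Put $(\psi_1,\psi_2,\psi_3)=(\xi^{-1},1,\xi^c)$. We call a point of $\cY$ classical if it lies above a classical $n$. These points accumulate at $x_0$ on every branch.

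\begin{lem}\label{family}
After shrinking the disc, the following hold.
\begin{itemize}
\item[i)] $\cY$ is reduced. There is a continuous pseudocharacter $\tr:G_{E,S}\to\OO(\cY)$ which interpolates the traces of the representations $\rho_y$ at classical points. Its image under \eqref{cong} is $\xi_n^{-1}+1+\xi_n^c$.
\item[ii)] For classical $y$ and $w|p$, we have $\Hom(\cR(\delta_{w,y}),D(\rho_y))\neq0$.
\item[iii)] On no branch through $x_0$ is $\tr$ a sum of three characters.
\end{itemize}
\end{lem}

{\it Proof:} i) By \eqref{regular}, $\cH$ acts semisimply on the classical fibres of $\bS$. So $\cY$ is reduced. The residue fields of the classical points lie in one finite extension of $k$. By the Hermite--Minkowski theorem, the $\rho_y$ then have finitely many reductions. The universal deformation ring of each residual determinant is Noetherian \cite{Ch}. Choose finitely many coefficients of Hecke polynomials which separate the reductions and topologically generate these rings. Shrink the disc until they vary by less than $1$ on $\cY$. They then define a map from a power series ring to $\OO(\cY)$. It factors through the deformation ring, because it does so at every classical point. The last assertion follows from Chebotarev's theorem.

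ii) By \eqref{regular}, the $\lambda_{1,w}$-line of the Weil--Deligne representation is killed by the monodromy operator. By \cite{Be}, it gives a submodule $\cR(\lambda_{1,w}\prod\sigma^{b_\sigma})$ of $D(\rho_y)$, where each $b_\sigma$ is an exponent of $\rho_y$. After multiplying by powers of the $t_\sigma$, we may take each $b_\sigma$ to be the largest one. For $\sigma\in\Sigma$, the exponents are $(-a_\sigma,0,1-a_\sigma-m)$ at $\sigma$ and $(a_\sigma+m-1,0,a_\sigma)$ at $\bar\sigma$. The resulting character is $\delta_{w,y}$.

iii) Suppose that $\tr=\psi'_1+\psi'_2+\psi'_3$ on a branch, where $\psi'_i$ deforms $\psi_i$. By ii), at each classical point we have $\delta_w=\hat\psi'_{i,w}\prod\sigma^{b_\sigma}$ for some $i$ and some $b_\sigma\geq0$. Evaluating at $p$ shows that the $b_\sigma$ are bounded. So one such identity holds on the whole branch. At $x_0$ it forces $i=1$ and $\prod\sigma^{b_\sigma}=\mathbf a_w$, because $\xi_w$ and $(\xi\xi^c)_w$ are non-trivial.

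Thus $\psi_1'\xi_n$ equals $\kappa_w$ at each $w|p$. It is unramified at $p$, so it has finite order, so it is trivial. Hence $\kappa_w=1$ and $\psi'_3=\psi_1'^\perp=\xi_n^c$. Then $\psi_2'$ has exponents $0$, so it is trivial too, and so is $\lambda_{2,w}$. The branch therefore carries the Eisenstein eigenvalues, contrary to Lemma~\ref{unique}. $\square$

\subsection{Lifting the period}
Let $\TT$ be the completed local ring of $\cY$ at $x_0$, and $R=\TT[G_{E,S}]/\ker\tr$. The characters $\psi_i$ are distinct. By \cite[Theorem 1.4.4]{BC2}, $R$ is a finite torsion-free $\TT$-module, and $1=e_1+e_2+e_3$ with idempotents $e_i$ attached to its three simple modules $\psi_i$. We have $e_iRe_i=\TT e_i$, and the $R_{ii'}=e_iRe_{i'}$ are isomorphic to fractional ideals. At each generic point of $\TT$, $R$ is a product of matrix algebras.

Fix $w|p$. For an $R$-module $V$ of finite length, put
$$P(V)=H^0(D(V)\otimes\delta_w^{-1}).$$
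This functor is left exact. By \S\ref{selmer}, $P(\psi_1)$ is a line and $P(\psi_2)=P(\psi_3)=0$. The next lemma is a variant of results of Kisin \cite{Ki} and of \cite[Chapter 3]{BC2}.

\begin{lem}\label{period}
For every non-zero quotient $V$ of $Re_1$ of finite length, the map $P(V)\to P(\psi_1)$ is non-zero.
\end{lem}

{\it Proof:} Consider a branch through $x_0$. By \cite[\S7]{BC1}, it has a finite covering by a smooth curve which carries, near a point above $x_0$, a free and generically semisimple representation with trace $\tr$. The $(\varphi,\Gamma)$-cohomology of its twist by $\delta_w^{-1}$ is computed by a perfect complex which commutes with base change \cite[\S4.4]{KPX}. By Lemma~\ref{family} ii), this complex has a non-zero $H^0$.

Let $\mathbf V$ be the direct sum, over the branches, of the completions of these representations. We obtain a compatible system $x_l\in P(\mathbf V/n^l\mathbf V)$ whose component on each branch is non-zero for large $l$.

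By left exactness, there is a smallest submodule $V_l\subset\mathbf V/n^l\mathbf V$ with $x_l\in P(V_l)$, and $V_{l+1}$ maps onto $V_l$. By minimality, $x_l$ has non-zero image in $P(V')$ for every non-zero quotient $V'$ of $V_l$. This excludes the quotients $\psi_2$, $\psi_3$ and $\psi_1\oplus\psi_1$. So $V_\infty=\varprojlim V_l\subset\mathbf V$ is a quotient of $Re_1$.

The map $Re_1\to V_\infty$ is non-zero at each generic point of $\TT$, where $Re_1$ is simple. As $Re_1$ is torsion-free, the map is an isomorphism. By the Artin--Rees lemma, $V$ is a quotient of some $V_l$. The image of $x_l$ in $P(V)$ has the required property. $\square$

\subsection{Application of Ribet's method}
We now prove \eqref{goal}, assuming $\Sel(\xi)=0$. Let $I$ be the kernel of $\TT\to\Lambda_r$. Since $\tr$ is a sum of three characters modulo $I$, we have $R_{ii'}R_{i'i}\subset Ie_i$ for $i\neq i'$ \cite[Proposition 1.5.1]{BC2}.

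\subsubsection{}
We claim that $R_{21}=R_{23}R_{31}$. If not, $Re_1$ has a quotient which is a non-split extension $0\to\psi_2\to V\to\psi_1\to0$ \cite[Theorems 1.5.5 and 1.5.6]{BC2}. Its class lies in $H^1(G_{E,S},\xi)$. By Lemma~\ref{period}, at each $w|p$ the extension splits over $\bt_wD(\psi_1)$. So the class lies in $\cL_w$. By \eqref{R} it is a non-zero element of $\Sel(\xi)$, which is a contradiction.

It follows that $R_{31}$ is a faithful $\TT$-module. Indeed, if it vanished at a generic point, so would $R_{21}$. On that branch, a character deforming $\psi_1$ would split off from $\tr$. By self-duality, so would a character deforming $\psi_3$. This contradicts Lemma~\ref{family} iii).

So the Fitting ideal of $R_{31}$ is zero. Hence the $\Lambda_r$-module $\bar R=R_{31}/IR_{31}$ has length at least $r$.

\subsubsection{}
We have $R_{32}R_{21}=R_{32}R_{23}R_{31}\subset IR_{31}$. So the quotient of $Re_1$ by $IRe_1+R\,R_{21}$ is an extension
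$$0\to\xi_n^c\otimes\bar R\to V\to\xi_n^{-1}\otimes\Lambda_r\to0 .$$
It is given by the cocycle $b(g)=\xi_n(g)\,e_3ge_1$, with values in $V'=\xi_n\xi_n^c\otimes\bar R$. By \cite[Theorem 1.5.5]{BC2}, pushing out gives an injection
\begin{equation}\label{inj}
\Hom_{\Lambda_r}(\bar R,\Lambda_r)\hookrightarrow H^1(G_{E,S},\xi_n\xi_n^c\otimes\Lambda_r).
\end{equation}

The map $g\mapsto(g^c)^{-1}$ induces an anti-involution of $R$. We may assume that it exchanges $e_1$ and $e_3$ \cite[Lemma 1.8.2]{BC2}. At each generic point, the matrix algebra containing $e_1$ also contains $e_3$. On it, the anti-involution is the adjunction for a bilinear form. This form is symmetric, as one sees by specializing to a classical point. So the anti-involution is the identity on $R_{31}$.

This gives $b(g^c)=-b(g)$. Since $\xi_n^+(c)=-1$, the image of \eqref{inj} lies in $H^1(G_{F,S},\xi_n^+\otimes\Lambda_r)$.

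\subsubsection{}
Let $w|p$. Modulo $I$ we have $\kappa=1$. So $P(\xi_n^{-1}\otimes\Lambda_r)$ is free of rank one over $\Lambda_r$, generated by multiplication by $\bt_w$. By Lemma~\ref{period}, a generator lifts to $P(V)$. Thus the class of $b$ at $w$ dies in $H^1(\bt_w^{-1}D(V'))$.

Apply the same fact at $\bar w$ and conjugate by $c$. Since $b(g^c)=-b(g)$, the class also dies in $H^1(\bar\bt_w^{-1}D(V'))$, where $\bar\bt_w=\prod_{\sigma\in\Sigma,\,\bar\sigma|w}t_{\bar\sigma}^{a_\sigma}$. The elements $\bt_w$ and $\bar\bt_w$ are coprime, so there is an exact sequence
$$0\to D(V')\to\bt_w^{-1}D(V')\oplus\bar\bt_w^{-1}D(V')\to(\bt_w\bar\bt_w)^{-1}D(V')\to0 .$$
Its last term has no $H^0$, because $(\xi\xi^c)_w\neq1$. Hence $b$ is trivial at $w$.

By Proposition~\ref{iwasawa}, the image of \eqref{inj} has length at most $e$. Its source has the same length as $\bar R$, which is at least $r$. This proves \eqref{goal}, and Proposition~\ref{key}. $\square$

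\section{Killing Selmer groups by twisting}

\subsection{Choice of $\mu$}\label{choice}
Let $e_E$ be the number of roots of unity in $E$. By Lemma~\ref{exist}, we can choose an admissible $\mu$ such that $\chi\mu$ is ramified at every place above $S_0$.

For $\xi=\chi\mu^j$, the character $\xi/\xi^c$ has infinite order unless $j=2a_\sigma-1$ for all $\sigma$. If there is such a $j$, we also require $(\xi/\xi^c)^{e_E}$ to be ramified at some place above $S_0$. This excludes only finitely many characters of $\OO_{E_v}^\times$.

Call a pair $(\nu,S)$ \emph{good} if:
\begin{itemize}
\item $\nu$ is a Hecke character of $E$ of finite order, trivial on $\A^\times$ and at the places above $S_0$;
\item $S\supset S_0$ is finite, $\mu$ and $\nu$ are unramified outside $S$, and $\chi\mu\nu$ is ramified at every place above $S$;
\item $\mu\nu$ and $\mu\nu^{-1}$ are admissible.
\end{itemize}
The trivial character gives a good pair, with $S$ the union of $S_0$ and the places where $\mu$ ramifies.

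\begin{prop}\label{twist}
For every $J\geq2$ there is a good pair $(\nu,S)$ such that $\Sel(\chi\mu^j\nu)=0$ for $1\leq j<J$.
\end{prop}

We pass to a limit over auxiliary primes, in the manner of Taylor and Wiles. The argument which preserves admissibility is that of the horizontal $p$-adic $L$-functions of \cite{KN}.

Let $(\nu_0,S)$ be good. Put $\xi^{(j)}=\chi\mu^j\nu_0$ for $1\leq j<J$, and $\mu_\pm=\mu\nu_0^{\pm1}$. Suppose that $\Sel(\xi)\neq0$ for one of the $\xi^{(j)}$, denoted by $\xi$. It is enough to find a good pair for which the sum of the dimensions of the Selmer groups is smaller.

\subsection{The auxiliary primes}
For $w\nmid p$ above $S$ we have $H^1(E_w,\xi)=0$. Since $\sum\dim\cL_w=d$, the Greenberg--Wiles formula shows that the dual Selmer group in $H^1(G_{E,S},\xi^{-1}\omega)$ has the same dimension as $\Sel(\xi)$. Choose integral cocycles $x$ and $y$ which represent non-zero classes in these two groups. All local invariants of $x\cup y$ vanish. After scaling $y$, we can therefore write $x\cup y=\partial z$ with $z\in C^1(G_{E,S},\OO(1))$.

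Let $E_\infty$ be the field generated by all $p$-power roots of the $S$-units of $E$, and let $\Gamma\subset G_{E,S}$ be the subgroup which fixes it. For $g\in\Gamma$ with $\xi(g)\neq1$, put
$$\beta(g)=z(g)-\frac{x(g)\,y(g)}{\xi(g)-1}.$$

\begin{lem}\label{element}
There is $g\in\Gamma$ such that all the $\xi^{(j)}(g)$, $\xi^{(j)}(g^c)$ and $\mu_\pm(g)$ differ from $1$, and $\beta(g)\neq\pm\beta(g^c)$.
\end{lem}

{\it Proof:} If a character $\psi$ is trivial on $\Gamma$, then by Kummer theory $\psi^{e_E}$ factors through $\Gal(E(\mu_{p^\infty})/E)$. So $(\psi/\psi^c)^{e_E}=1$. By \S\ref{choice}, the characters of the statement are therefore non-trivial on $\Gamma$, and all but at most two have infinite image. Their kernels cannot cover $\Gamma$. Choose $g_0\in\Gamma$ outside them.

Let $\Gamma'$ be the intersection of $\Gamma$ with the closed commutator subgroup of $G_{E,S}$. The group $G_{E,S}/\Gamma'$ is an extension of an abelian group by a group on which it acts through $\omega$. The characters $\xi$ and $\xi^{-1}\omega$ differ from $1$ and $\omega$. By inflation and restriction, $x$ and $y$ restrict to non-zero homomorphisms on $\Gamma'$.

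The homomorphisms $x,y,x^c,y^c$ transform under conjugation by $\xi$, $\xi^{-1}\omega$, $\xi^c$, $(\xi^c)^{-1}\omega$. These four characters are distinct, since $\xi\neq\xi^c$ and $|\xi|\neq\nm^{1/2}$. So the four homomorphisms are linearly independent.

On $[\Gamma',\Gamma']$ the function $z$ is additive, and on commutators it is $\pm x\wedge y$. Hence there is $\gamma\in[\Gamma',\Gamma']$ with $z(\gamma)\neq\pm z(\gamma^c)$. We have $\beta(g_0\gamma^i)=\beta(g_0)+iz(\gamma)$, and similarly after conjugation by $c$. So $g=g_0\gamma^i$ works for some $i$. $\square$

\medskip
By Chebotarev's theorem, choose primes $\mathfrak q_i$ of $E$ outside $S$, split over $F$, whose Frobenius elements $g_i$ tend to $g$. We may assume that $\mathrm N\mathfrak q_i\equiv1\bmod p^i$ and that the $S$-units are $p^i$-th powers modulo $\mathfrak q_i$. The $S$-class group is trivial. So there is a character $G_E\to\Z/p^i$ which is totally ramified at $\mathfrak q_i$, unramified elsewhere, and trivial at the places above $S$. Let $\nu_i$ be this character minus its conjugate.

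For a $p^i$-th root of unity $\zeta\neq1$, the character $\nu_0\zeta^{\nu_i}$ satisfies the first two conditions for a good pair, with $S$ enlarged by the place below $\mathfrak q_i$. Call this larger set $S_i$.

\subsection{The Selmer groups}

\begin{lem}\label{drop}
After passing to a subsequence of the $\mathfrak q_i$, the following holds for all but finitely many $p$-power roots of unity $\zeta$. For $i$ large in terms of $\zeta$, we have $\dim\Sel(\xi^{(j)}\zeta^{\nu_i})\leq\dim\Sel(\xi^{(j)})$ for all $j$, with strict inequality for $\xi$.
\end{lem}

{\it Proof:} Fix $j$. Put $\OO_i=\OO[[X]]/((1+X)^{p^i}-1)$. Let $C_i$ be the Selmer complex of $\xi^{(j)}(1+X)^{\nu_i}$ over $\OO_i$, for the group $G_{E,S_i}$, with no condition outside $p$. At $w|p$ the character $\nu_i$ is trivial, and we take as local condition the free $\OO_i$-module on integral cocycles which represent a basis of $\cL_w$. Then $H^1$ of the fibre of $C_i[1/p]$ at $X=\zeta-1\neq0$ is $\Sel(\xi^{(j)}\zeta^{\nu_i})$.

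The $C_i$ are perfect, and their cohomology modulo the maximal ideal is bounded. So they are represented by free complexes of bounded ranks. Along a subsequence, the differentials converge to those of a complex $C_\infty$ over $\OO[[X]]$.

Since $\xi^{(j)}(g)$ and $\xi^{(j)}(g^c)$ differ from $1$, the local cohomology of $\xi^{(j)}$ at $\mathfrak q_i$ and $\bar{\mathfrak q}_i$ has bounded order. So $C_i/X$ differs from the Selmer complex for $G_{E,S}$ by groups of bounded order. Hence $H^1(C_\infty/X)$ has rank $s=\dim\Sel(\xi^{(j)})$. The generic rank $s'$ of $H^1(C_\infty)$ is at most $s$.

For all but finitely many $\zeta$, the differentials of $C_\infty$ have their generic ranks at $\zeta-1$. For large $i$, those of $C_i$ have at least these ranks there. So $\dim\Sel(\xi^{(j)}\zeta^{\nu_i})\leq s'$. It remains to show that $s'<s$ for $\xi$.

Suppose that $s'=s$. Then every class in $H^1(C_\infty/X)[1/p]$ lifts modulo $X^2$. We may assume that the images of $x$ in the $C_i/X$ converge. After multiplying $x$ and $z$ by a fixed power of $p$, we get the following. For each $l$ and all large $i$, $x$ lifts to a Selmer cocycle $x+Xx'$ modulo $(X^2,p^l)$. Thus $\partial x'=-\nu_i\cup x$, and
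$$\nu_i\cup z-x'\cup y$$
is a $2$-cocycle with values in $(\OO/p^l)(1)$. The sum of its local invariants is zero. We compute them up to errors killed by a fixed power of $p$.

At the places above $S$ we have $\nu_i=0$. There the invariant vanishes, by orthogonality at $p$ and because $y$ is torsion at the other places. At $\mathfrak q_i$ we have $x=\partial x_1$, with $x_1=x(g_i)/(\xi(g_i)-1)$ of bounded denominator. So $x'-\nu_i\cup x_1$ is a cocycle, and its cup product with $y$ is negligible. What remains is $\nu_i\cup(z-x_1\cup y)$. The second factor is an unramified homomorphism with value $\beta(g_i)$ at $g_i$. So the invariant is $\epsilon_i\beta(g_i)$ for a unit $\epsilon_i$. By conjugation, the invariant at $\bar{\mathfrak q}_i$ is $\pm\epsilon_i\beta(g_i^c)$.

Letting $i$ and then $l$ tend to infinity gives $\beta(g)=\pm\beta(g^c)$. This contradicts Lemma~\ref{element}. $\square$

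\subsection{The theta periods}
Choose $\Phi$ with $\theta_{\mu_+}(\Phi)\neq0$, equal to $\Phi_v^0$ outside $S$. Up to a positive constant, $\theta_{\mu_+}(\Phi)$ is a finite sum $\sum_\alpha\mu_{+,u}(\alpha)^{-1}\theta(W(\alpha)\Phi)$ over ideles $\alpha$ supported on $S$.

For $b\in(\OO_E/\mathfrak q_i)^\times$, define $\Phi_b$ by replacing the component of $\Phi$ at the place below $\mathfrak q_i$ with the indicator function of $b+\mathfrak q_i$, in the model c). Put
$$\Theta_{i}^+(\zeta)=\sum_{\alpha,b}\mu_{+,u}(\alpha)^{-1}\zeta^{-\nu_i(b)}\,\theta(W(\alpha)\Phi_b).$$
This is a non-zero multiple of $\theta_{\mu_+\zeta^{\nu_i}}(\Phi_1)$. We regard it as a polynomial in $\zeta$.

By finite Fourier inversion, $\Phi_b$ is a combination of translates of $\Phi$ under $N(\A_f)$, with $p$-integral coefficients. By Lemma~\ref{bounded}, the coefficients of $\Theta_i^+$ are bounded independently of $i$. By c), $\Theta_i^+(1)$ is a fixed non-zero multiple of $1-\mu_+(g_i)$, so its valuation is bounded. Define $\Theta_i^-$ in the same way from $\mu_-$ and $-\nu_i$.

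By the theory of Newton polygons, the sum of $\val(\zeta-1)$ over the $p$-power roots of unity which are zeros of $\Theta_i^+\Theta_i^-$ is bounded by a constant $C$ independent of $i$. For each $l\geq1$, the roots of unity of order $p^l$ contribute $1$ in total. Fix more than $C$ values of $l$, large enough to avoid the exceptions of Lemma~\ref{drop}, and then take $i$ large. Some $\zeta$ of one of these orders is not a zero.

The pair $(\nu_0\zeta^{\nu_i},S_i)$ is then good, and the sum of the dimensions has decreased. This proves Proposition~\ref{twist}. $\square$

\section{End of the proof}

Suppose that $L(\chi,0)=0$ and $H^1_f(E,\chi_p)=0$. By \eqref{selfaux} below we will reach a contradiction. Note first that $\Sel(\chi)=0$, by \eqref{selff}.

Choose $\mu$ as in \S\ref{choice}, and let $L_p$ be the function of Proposition~\ref{Lp}. It vanishes at $0$. It is not identically zero, since $L^*(\chi_n)$ is a convergent Euler product for classical $n$. So it has finitely many zeros. Choose $J\geq2$ in $M\Z$ with $L_p(-J)\neq0$. The factors $L_w(\chi_n,0)$ and $L_w(\chi_{n-J},0)$ have order $0$ by \S\ref{orders}, because $\chi_w$ and $(\chi\mu^J)_w$ are non-trivial. Hence
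\begin{equation}\label{selfaux}
\ord\frac{L^*(\chi_n\mu^J)}{L^*(\chi_n)}=\ord\frac{L_p(n-J)}{L_p(n)}<0 .
\end{equation}

Let $(\nu,S)$ be given by Proposition~\ref{twist}. Consider the characters
$$\xi^{(0)}=\chi,\qquad\xi^{(j)}=\chi\mu^j\nu\quad(1\leq j<J),\qquad\xi^{(J)}=\chi\mu^J .$$
Each ratio $\xi^{(j+1)}/\xi^{(j)}$ is one of the admissible characters $\mu\nu$, $\mu$, $\mu\nu^{-1}$. No $\xi^{(j)}$ equals $\nm$ at a place above $S$: for $j=1$ it is ramified there, and for $j\neq1$ its absolute value is not $\nm$. So \eqref{R} holds at each step. Moreover,
\begin{equation}\label{selff}
\Sel(\xi^{(0)})\subset H^1_f(E,\chi_p)=0\qquad\text{and}\qquad\Sel(\xi^{(j)})=0\quad(1\leq j<J),
\end{equation}
by \S\ref{selmer} and Proposition~\ref{twist}. Proposition~\ref{key} therefore gives
$$\ord\frac{L^*(\xi^{(j+1)}_n)}{L^*(\xi^{(j)}_n)}\geq0\qquad(0\leq j<J).$$
The sum of these inequalities contradicts \eqref{selfaux}. Theorem~\ref{main} follows. $\square$

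\end{document}
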